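\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BR}{{\mathbb{R}}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BL}{{\mathbb{L}}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cH}{{\mathcal{H}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\im}{\operatorname{Im}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{cor}[lma]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmr}[lma]{Remark}
\newtheorem{ntt}[lma]{Notation}
\newtheorem{exm}[lma]{Example}
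\newtheorem{dsc}[lma]{}

\begin{document}

\title[Complex structures on $M^4\times T^2$]
{Rank one degenerations of complex tori and complex structures on $M^4\times T^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complex structure on $M\times T^2$ for every closed
oriented four-manifold $M$ with a genus one Lefschetz fibration, where
the critical points may have either sign. We deduce that $M\times T^2$
is a complex manifold, as Yau's conjecture predicts, for every closed
simply connected four-manifold $M$ which is not spin, and for every
spin one with $2\chi\ge3|\sigma|$. This covers all simply connected
$M$ with $b_2\le41$, and all those with an Einstein metric. The cases
known before were the homotopy types of complex surfaces and of $S^4$.
The torus can be replaced by any product of two odd-dimensional
spheres.
\end{abstract}

\maketitle

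\section{Introduction}

The product of a closed oriented four-manifold $M$ with the two-torus
is always almost complex, since it is a spin$^c$ six-manifold. Yau's
conjecture \cite{yau}, that a closed almost complex manifold of real
dimension at least six admits a complex structure, thus predicts that
$M\times T^2$ is complex even when $M$ is not almost complex. This is
open already for simply connected $M$. In this paper we prove it for
every $M$ which carries an achiral Lefschetz fibration of genus one,
over a base of any genus.

The negative critical points of such a fibration prevent it from being
holomorphic. After multiplying by $T^2$ the fibers are real four-tori,
and a singular fiber of either sign becomes a rank one degeneration of
complex two-tori: a $\BP^1$-bundle over an elliptic curve, two
sections of which are glued with a shift. The sign survives only as
the orientation of this elliptic curve. What is needed is then a
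holomorphic period map with prescribed monodromy and prescribed
orientations at the degenerations. We get it from an elementary
existence theorem for holomorphic sections of open cones in a vector
bundle over a curve.

These fibrations and their blow-ups realize most intersection forms.
As a result we prove (Theorem \ref{Tmain}) that \emph{for a closed
simply connected smooth four-manifold $M$, the product $M\times T^2$
admits a complex structure if $M$ is not spin, and also if $M$ is spin
and satisfies the Hitchin--Thorpe inequality
$2\chi(M)\ge3|\sigma(M)|$.} For instance, this applies to
$\CP^2\#\CP^2$ and to $K3\#(S^2\times S^2)$, which are not almost
complex with either orientation. We do not settle the remaining spin
cases. They all have $b_2\ge42$, and $K3\#K3$ is one of them.

For $M=S^4$ the question was asked by Calabi \cite{calabi}, and was
recently answered by Gao, Tang and Yan \cite{gty1}. Apart from this,
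to our knowledge the only simply connected cases known were those in
which $M$ has the homotopy type of a complex surface. Torus fibrations
have also produced complex structures on $S^6$ (\cite{ac}, see
\cite{engel}) and on $S^2\times S^4$ \cite{gfl}. Gao, Tang and Yan
write down one period matrix with two degenerations, based on the
twistor family of Blanchard \cite{blanchard}; the idea of compensating
for a negative fiber by a reflection of $T^2$ is theirs. Viaclovsky
\cite{viaclovsky} attaches twistor curves to a given holomorphic
period map to obtain new ones. Our argument requires neither a formula
nor a holomorphic period map to start from, and so it applies to
arbitrary monodromy. This is what gives the spin manifolds of nonzero
signature.

All manifolds are smooth and connected, and we write
$T=\BR^2/\BZ^2$ and $\ee(z)=e^{2\pi iz}$.

\section{Holomorphic sections of open cones}\label{Scones}

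\subsection*{Ruled cones}
\begin{ntt}
In this section $B$ is a compact Riemann surface and $\cH$ is a
holomorphic vector bundle on $B$. By a \emph{cone} we mean an open
subset $\Omega$ of the total space of $\cH$ which is stable under
multiplication by $\BC^*$. If $L$ is a line bundle, a section of
$\cH\otimes L$ is said to take values in $\Omega$ if it does so in
local trivializations of $L$. This does not depend on the
trivializations.
\end{ntt}

\begin{dfn}
A cone $\Omega$ is \emph{ruled} if there are a finite set
$S\subset B$ and a continuous map $j:\Omega|_{B\sm S}\to\cH$ over $B$
such that
\[
 \lambda\omega+\mu j(\omega)\in\Omega\qquad\text{for all }
 \omega\in\Omega|_{B\sm S},\ (\lambda,\mu)\in\BC^2\sm\{0\}.
\]
No regularity of $j$ near $S$ is assumed.
\end{dfn}

\begin{dsc}[Approximation]\label{Fapprox}
We use the following form of the theorems of Mergelyan and Runge
(\cite{bishop}, \cite{royden}). Let $Z\subset B$ be finite, and let
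$C\subset B\sm Z$ be a compact set with empty interior such that every
component of $B\sm C$ meets $Z$. Then every continuous function on $C$
is a uniform limit of meromorphic functions on $B$ with poles in $Z$.

The same then holds for sections of $\cH$. Indeed, $\cH(NZ)$ is
globally generated for large $N$. So a continuous section over $C$ is
a combination, with continuous coefficients, of finitely many
meromorphic sections with poles in $Z$.
\end{dsc}

\subsection*{The existence theorem}
\begin{thm}\label{Tcone}
If a ruled cone $\Omega\subset\cH$ has a continuous section over $B$,
then for some holomorphic line bundle $L$ there is a holomorphic
section of $\cH\otimes L$ with values in $\Omega$.
\end{thm}

\begin{rmr}
The principle that rational curves in the target make holomorphic maps
from a compact curve flexible is well known; see \cite{gournay} and
\cite{dgx} for approximation theorems of this kind. Here the rational
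curves are lines, which lets us write the section as a finite sum. As
in Viro's patchworking, different terms dominate on different parts
of $B$.
\end{rmr}

\begin{proof}[Proof of Theorem \ref{Tcone}]
Let $a$ be a continuous section of $\Omega$. Choose a nonconstant
meromorphic function $g$ vanishing on $S$. Let $Z_-$ and $Z_+$ be its
sets of zeros and poles, and put $Z=Z_-\cup Z_+$ and
$\varphi=\log|g|$. Call a section of $\cH$ \emph{regular} if it is
meromorphic on $B$ and holomorphic off $Z$.

By Riemann--Roch there is a regular section $s_-$ which is holomorphic
at the points of $Z_-$ and agrees with $a$ at these points. Similarly
we get $s_+$ for $Z_+$. Since $\Omega$ is open, we can use a cutoff
function to change $a$ so that $a=s_\pm$ near $Z_\pm$. Fix $c>1$ such
that $a=s_\pm$ wherever $\pm\varphi\ge c-1$. On the compact set
$K=\{|\varphi|\le c+1\}$ put $b=j(a)$. The vectors
\begin{equation}\label{Ecompact}
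 a(x)\quad(x\in B),\qquad
 \lambda a(x)+\mu b(x)\quad(x\in K,\ \max(|\lambda|,|\mu|)=1)
\end{equation}
form a compact subset of $\Omega$. Fix a Hermitian metric on $\cH$,
and choose $\epsilon>0$ so that every vector at fiberwise distance
less than $3\epsilon$ from this set lies in $\Omega$.

For $|t|\le c$ the level set $\{\varphi=t\}$ has empty interior, and
by the maximum principle every component of its complement meets $Z$.
By \ref{Fapprox}, each of $a$ and $b$ differs by less than $\epsilon$
from a regular section on this level set, and hence on all nearby
ones. By compactness of $[-c,c]$ we can therefore find numbers
\[
 -\infty=t_0<t_1=-c<t_2<\dots<t_{2n}=c<t_{2n+1}=+\infty,
\]
regular sections $s_0=s_-,s_1,\dots,s_{2n}=s_+$, and a number
$\eta\in(0,1)$ less than half of every difference $t_{i+1}-t_i$, such
that
\begin{equation}\label{Eapprox}
 \text{on }\{t_i-\eta\le\varphi\le t_{i+1}+\eta\}:\qquad
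 \begin{cases}|s_i-a|<\epsilon&\text{for $i$ even,}\\
 |s_i-b|<\epsilon&\text{for $i$ odd.}\end{cases}
\end{equation}
Put $g_0=1$ and $g_i=e^{-t_i}g\,g_{i-1}$, so that
$|g_i/g_{i-1}|=e^{\varphi-t_i}$. For a positive integer $k$ define
\[
 s=\sum_{l=0}^{2n}g_l^k\,s_l .
\]

We estimate $s/g_i^k$ on $R_i=\{t_i\le\varphi\le t_{i+1}\}$. On this
set $|g_l/g_i|\le1$ for all $l$. For $l\ne i$ we even have
$|g_l/g_i|\le e^{-\eta}$, with two possible exceptions: $l=i-1$ where
$\varphi<t_i+\eta$, and $l=i+1$ where $\varphi>t_{i+1}-\eta$. At a
given point at most one exception occurs, and if one does, the point
lies in $K$. Moreover, for $l\ne i$ the function $g_l/g_i$ vanishes on
$Z\cap R_i$, so there is an $N$ for which all the sections
$(g_l/g_i)^Ns_l$ are bounded on $R_i$. Thus, uniformly on $R_i$,
\[
 s/g_i^k=s_i+\mu\,s_{i\pm1}+O(e^{-\eta(k-N)}),\qquad|\mu|\le1,
\]
where the middle term is present only at the exceptional points.

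For large $k$ it follows from \eqref{Eapprox} that $s/g_i^k$ has no
poles on $R_i$, and stays within $3\epsilon$ of the set
\eqref{Ecompact}. So it takes values in $\Omega$. Hence $s$ is the
required section, with $L$ given by $2nk$ times the polar divisor
of $g$.
\end{proof}

\section{Complex two-tori and rank one degenerations}\label{Stori}

\subsection*{Families over a disc}
\begin{ntt}[The Tate curve --- see \cite{kodaira}]
Let $\cV$ be the smooth toric surface which contains $(\BC^*)^2$, with
coordinates $(u,q)$, and is covered by copies of $\BC^2$ with
coordinates
\[
 x_n=q^{-n}u,\qquad y_n=q^{n+1}u^{-1}\qquad(n\in\BZ).
\]
The function $q=x_ny_n$ is holomorphic on $\cV$, and its zero set is
an infinite chain of rational curves. We write $\cV_\Delta$ for the
preimage of a set $\Delta\subset\BC$ under $q$. The map $u\mapsto qu$
extends to an automorphism of $\cV$ which shifts the chain.
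Multiplication of $u$ by a nowhere vanishing function on $\Delta$
extends to $\cV_\Delta$.

Over $|q|<1$ the group generated by $u\mapsto qu$ acts freely and
properly discontinuously. The quotient is the Tate curve. It is proper
over the unit disc, and its only singular fiber is a rational curve
with one node.
\end{ntt}

\begin{dfn}[Admissible periods]\label{Dadm}
Let $\Delta$ be a disc about $0$ with coordinate $q$, and put
$\ell=\log q/2\pi i$. On $\Delta\sm\{0\}$ consider the local system
$\Lambda=\BL\oplus\BZ^2$, where $\BL$ has a multivalued basis
$\delta,\gamma$ which becomes $\delta,\gamma+\delta$ after a
counterclockwise turn. Fix a basis $e_1,e_2$ of $\BZ^2$, of either
orientation. The sections
\[
 \delta,\qquad\hat\gamma=\gamma-\ell\delta,\qquad e_1,\qquad e_2
\]
of $\Lambda\otimes\cO$ are single valued. Declaring them to be a frame
extends $\Lambda\otimes\cO$ to a vector bundle $\cE$ on $\Delta$.

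Let $W$ be a holomorphic bundle of rank two on $\Delta$, and let
$\Pi:\cE_q\to W_q$ be a linear map. If $\Pi(\delta),\Pi(e_1)$ is a
complex basis of $W_q$, we write in this basis
\[
 \Pi(\hat\gamma)=(\alpha,\beta),\qquad\Pi(e_2)=(\kappa,\tau).
\]
For $q=0$ we call $\Pi$ \emph{admissible} if $\Pi(\delta),\Pi(e_1)$ is
a complex basis and $\im\tau>0$. For $q\ne0$ we call $\Pi$ admissible
if $\Pi(\delta),\Pi(\gamma),\Pi(e_1),\Pi(e_2)$ is a positively
oriented real basis of $W_q$.
\end{dfn}

\begin{lma}\label{Lopen}
The admissible maps form a cone in $\Hom(\cE,W)$.
\end{lma}
\begin{proof}
Only openness at an admissible map over $q=0$ needs an argument. Near
such a map $\alpha,\beta,\kappa$ are bounded, and $\im\tau$ is bounded
below by a positive constant. For $q\ne0$ we have
$\Pi(\gamma)=(\ell+\alpha,\beta)$, and the real determinant of
$\Pi(\delta),\Pi(\gamma),\Pi(e_1),\Pi(e_2)$ is
\[
 \im(\ell+\alpha)\im\tau-\im\beta\im\kappa.
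\]
This is positive for small $q$, since $\im\ell\to+\infty$ as $q\to0$.
\end{proof}

\begin{prp}\label{Pfill}
Let $\Pi:\cE\to W$ be holomorphic and everywhere admissible. After
shrinking $\Delta$, the family of complex tori $W/\Pi(\Lambda)$ over
$\Delta\sm\{0\}$ extends to a complex threefold $X_\Delta$, proper
over $\Delta$, with the following properties.
\begin{enumerate}
\item Translation by $T\subset\Lambda_\BR/\Lambda$ extends to a free
action on $X_\Delta$ by holomorphic maps.
\item The fibration $X_\Delta/T\to\Delta$ is diffeomorphic to the Tate
curve over a neighborhood of $0$.
\item The orbit over the node is a complex curve, whose complex
orientation is the one given by $e_1,e_2$.
\end{enumerate}
\end{prp}
\begin{proof}
We may assume that $\alpha,\beta,\kappa,\tau$ are holomorphic on
$\Delta$ and that $\im\tau>0$. Let $\BZ\gamma\times\BR^2$ act on
$\cV_\Delta\times\BC$, over $\Delta$, by the commuting holomorphic
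maps
\[
 \begin{aligned}
 \gamma:(u,z)&\longmapsto(q\,\ee(\alpha)u,\ z+\beta),\\
 r_1e_1+r_2e_2:(u,z)&\longmapsto(\ee(r_2\kappa)u,\ z+r_1+r_2\tau).
 \end{aligned}
\]
We define $X_\Delta$ as the quotient by $\BZ\gamma\times\BZ^2$. Over
$q\ne0$ the map $(z_1,z_2)\mapsto(\ee(z_1),z_2)$ identifies
$W/\Pi(\Lambda)$ with this quotient.

Since $\im\tau>0$, the hypersurface $z=0$ is a global slice for
$\BR^2$. Thus $\cV_\Delta\times\BC$ is a trivial principal
$\BR^2$-bundle over $\cV_\Delta$. Write $\beta=\beta_1+\beta_2\tau$,
with $\beta_1,\beta_2$ smooth real functions of $q$. Then $\gamma$
acts on the base of this bundle by
\[
 u\longmapsto q\,m(q)\,u,\qquad m=\ee(\alpha-\beta_2\kappa).
\]
The function $m$ is smooth and nowhere zero. So for small $\Delta$ the
map $q\mapsto q'=q\,m(q)$ is an orientation preserving diffeomorphism
onto a neighborhood $\Delta'$ of $0$ in the unit disc. The map
$(u,q)\mapsto(u,q')$ is given in the charts by
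\[
 (x_n,y_n)\longmapsto(m^{-n}x_n,\ m^{n+1}y_n),
\]
and hence extends to a diffeomorphism $\cV_\Delta\to\cV_{\Delta'}$. It
conjugates the action of $\gamma$ to $u\mapsto q'u$.

It follows that $\BZ\gamma\times\BR^2$ acts freely and properly on
$\cV_\Delta\times\BC$, and that the quotient is the Tate curve over
$\Delta'$. So $X_\Delta$ is a complex manifold and a principal
$T$-bundle over this Tate curve, which proves properness, (1) and (2).
The orbit over the node is the image of $\{x_0=y_0=0\}\times\BC$. It
is the curve $\BC/(\BZ+\tau(0)\BZ)$, with $e_1,e_2$ corresponding to
$1,\tau(0)$. This proves (3).
\end{proof}

\begin{rmr}
The central fiber is the $\BP^1$-bundle over $\BC/(\BZ+\tau(0)\BZ)$
associated with the degree zero line bundle given by $\kappa(0)$, with
its two distinguished sections glued after a shift by $\beta(0)$. For
$\kappa=\beta$ this is Mumford's rank one degeneration
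\cite{mumford}. The same quotient is used without a polarization, for
one particular $\Pi$, in \cite[Section 4]{gty1}.
\end{rmr}

\subsection*{Periods for an achiral fibration}
\begin{dfn}[Genus one fibrations]
By a \emph{genus one fibration} we mean an achiral Lefschetz fibration
of genus one with nonseparating vanishing cycles. This is a smooth map
$f:M\to B$ from a compact oriented four-manifold onto a compact
oriented surface, with $\partial M=f^{-1}(\partial B)$, whose regular
fibers are tori and whose singular fibers are spheres with one double
point. The critical points are these double points. They lie in the
interior, and near each of them $f=xy$ in some complex valued
coordinates, the coordinate on $B$ being compatible with its
orientation. The critical point is \emph{positive} if $(x,y)$ is
compatible with the orientation of $M$, and \emph{negative} otherwise.

We denote by $P\subset B$ the set of critical values, and by $\BL$ the
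oriented local system on $B\sm P$ formed by the groups
$H_1(f^{-1}(b),\BZ)$.
\end{dfn}

\begin{dsc}\label{Ffib}
We need three standard facts; see \cite[Chapter 8]{gs},
\cite{matsumoto1} and \cite{matsumoto2}.
\begin{enumerate}
\item\label{Ipl} Near a critical value, $\BL$ has a basis
$\delta,\gamma$ as in Definition \ref{Dadm}. It is positively oriented
for a positive critical point, and negatively oriented for a negative
one.
\item\label{Iunique} If $\partial B\ne\emptyset$, then the fibration
is determined by its monodromy, up to orientation preserving
diffeomorphisms of $M$ and $B$.
\item\label{Isign} If $B=S^2$ and there are $k_+$ positive and $k_-$
negative critical points, then $\chi(M)=k_++k_-$ and
$\sigma(M)=-\frac23(k_+-k_-)$.
\end{enumerate}
\end{dsc}

\begin{ntt}\label{Nglobal}
Let $f:M\to B$ be a genus one fibration with $B$ closed, and give $B$
a complex structure compatible with its orientation. Put
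$\Lambda=\BL\oplus\BZ^2$, with the product orientation. At each
$p\in P$ we choose $\delta,\gamma$ as in \ref{Ffib}(\ref{Ipl}). We
take $e_1,e_2$ to be the standard basis of $\BZ^2$ if the critical
point is positive, and the standard basis in the reverse order if it
is negative.

In both cases $\delta,\gamma,e_1,e_2$ is a positively oriented basis
of $\Lambda$. Definition \ref{Dadm} extends $\Lambda\otimes\cO$ to a
bundle $\cE$ on $B$, and near every $p\in P$ admissibility over a
point $b\ne p$ means that $\Pi:\Lambda_{b}\otimes\BR\to W_b$ is an
orientation preserving isomorphism. We take this as the definition of
admissibility over all of $B\sm P$.
\end{ntt}

\begin{prp}\label{Pperiods}
There are a holomorphic bundle $V$ of rank two on $B$ and a
holomorphic map $\Pi:\cE\to V$ which is admissible at every point
of $B$.
\end{prp}
\begin{proof}
Fix $b_0\in B\sm P$, and let $W$ be either $\cO\oplus\cO$ or
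$\cO\oplus\cO(b_0)$. In both cases $W$ is trivialized off $b_0$. By
Lemma \ref{Lopen} the admissible maps form a cone $\Omega$ in
$\cH=\Hom(\cE,W)$.

This cone is ruled. Indeed, for $b\notin P\cup\{b_0\}$ the fiber
$\cH_b$ is the space of real linear maps
$\Lambda_b\otimes\BR\to\BC^2$. Put $J(w_1,w_2)=(-\bar w_2,\bar w_1)$
and $j(\Pi)=J\circ\Pi$. For $w\ne0$ the vectors $w,Jw$ are a complex
basis of $\BC^2$, so the real linear map $\lambda+\mu J$ is invertible
for $(\lambda,\mu)\ne0$. It preserves orientation because
$\BC^2\sm\{0\}$ is connected. Hence
$\lambda\Pi+\mu j(\Pi)=(\lambda+\mu J)\circ\Pi$ is admissible whenever
$\Pi$ is.

Next we find a continuous section. Since $\Omega$ is open and has
nonempty fibers, it has sections over small closed discs about the
points of $P$. Over $B\sm P$ it is a fiber bundle with connected fiber
$GL_4^+(\BR)$. The complement of a small open disc about $b_0$
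deformation retracts onto the union of the discs about $P$ and a
graph, so the sections extend to this complement. The obstruction to
extending over the last disc lies in $\pi_1(GL_4^+(\BR))=\BZ/2$. This
group is generated by the loop $\mathrm{diag}(1,e^{i\theta})$ in
$GL_2(\BC)$, so the obstruction vanishes for one of our two choices
of $W$.

For this choice Theorem \ref{Tcone} gives $\Pi$, with $V=W\otimes L$.
\end{proof}

\section{Complex structures on $M\times T^2$}

\subsection*{Invariant complex structures}
\begin{dfn}
Let $M$ be a closed oriented four-manifold. An \emph{invariant complex
structure} on $M\times T$ is a complex structure which induces the
product orientation, and for which the translations by $T$ are
holomorphic. An orbit $\{x\}\times T$ is \emph{elliptic} if it is a
complex curve. It is then \emph{positive} if its complex orientation
is the standard orientation of $T$, and \emph{negative} otherwise.
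\end{dfn}

\begin{thm}\label{Tfib}
If the closed four-manifold $M$ has a genus one fibration $f:M\to B$,
then $M\times T$ has an invariant complex structure. It can be chosen
so that the orbit over each critical point of $f$ is elliptic, with
the sign of that critical point.
\end{thm}
\begin{proof}
Take $\Pi$ from Proposition \ref{Pperiods}, form the family
$V/\Pi(\Lambda)$ over $B\sm P$, and complete it by Proposition
\ref{Pfill}. We obtain a compact complex threefold $X\to B$ on which
$T$ acts freely by holomorphic maps. Over $B\sm P$ we have smoothly
\begin{equation}\label{Esplit}
 X|_{B\sm P}=\Lambda_\BR/\Lambda=(\BL_\BR/\BL)\times T.
\end{equation}
By Proposition \ref{Pfill}, the quotient $N=X/T$ is therefore a genus
one fibration over $B$ with the same monodromy as $M$. By the choice
of $e_1,e_2$ in \ref{Nglobal}, the orbits over its critical points are
complex curves of the required signs. We will now reglue $X$ along one
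smooth fiber to make it equivariantly diffeomorphic to $M\times T$.

Let $D=\{|t|\le1\}$ be a closed disc in a holomorphic chart of
$B\sm P$, and let $B_0$ be the complement of its interior. We use the
subscript $0$ for restrictions to $B_0$. The principal bundle
$X_0\to N_0$ is trivial. Indeed, by \eqref{Esplit} its two Chern
classes vanish off the singular fibers. So their Poincar\'e duals in
$H_2(N_0,\partial N_0;\BZ)$ are combinations of the classes of the
singular fibers. These classes are zero, as each singular fiber is
homologous to a fiber over $\partial B_0$.

Together with \ref{Ffib}(\ref{Iunique}) this gives a $T$-equivariant,
orientation and fiber preserving diffeomorphism
$\Psi:X_0\to M_0\times T$. After an isotopy in a collar, we may assume
that $\Psi$ covers the identity of $\partial B_0$.

Let $F$ be the fiber of $\BL_\BR/\BL$ over the center of $D$. By
\eqref{Esplit} we have $X|_D=D\times F\times T$, and we also choose an
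equivariant trivialization $M|_D\times T\cong D\times F\times T$. Over
$\partial D$ the map $\Psi$ then becomes a loop $\psi$ in the group
\[
 \cG=C^\infty(F,T)\rtimes\Diff(F)
\]
of $T$-equivariant diffeomorphisms of $F\times T$, and $M\times T$ is
obtained by gluing $X_0$ to $X|_D$ by $\psi$. Changing the second
trivialization by a constant element of $\cG$, we may assume that
$\psi(1)$ is the identity. Up to equivariant diffeomorphism, the
result of the gluing depends only on the homotopy class of $\psi$.

The identity component of $C^\infty(F,T)$ deformation retracts onto
the constants. By \cite{ee}, that of $\Diff(F)$ deformation retracts
onto the translations. We may thus assume that $\psi(\ee(\theta))$ is
the translation of $F\times T$ by $\theta\nu$, for some section $\nu$
of $\Lambda$ over $D$. But this is the restriction to $|t|=1$ of the
translation by
\[
 \frac{\log t}{2\pi i}\,\Pi(\nu),
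\]
which is a well defined $T$-equivariant biholomorphism of $X$ over an
annulus containing $\partial D$. Hence the complex structures of $X_0$
and $X|_D$ glue to an invariant complex structure on $M\times T$.
\end{proof}

\begin{lma}\label{Lblow}
Suppose that $X=M\times T$ has an invariant complex structure with an
elliptic orbit $E$. Then the blow-up $\hat X$ of $X$ along $E$ gives
an invariant complex structure on $(M\#\ol{\CP}{}^2)\times T$ if $E$
is positive, and on $(M\#\CP^2)\times T$ if $E$ is negative. The
exceptional divisor contains an elliptic orbit of the same sign
as $E$.
\end{lma}
\begin{proof}
The action of $T$ lifts to $\hat X$, and the map $\hat X\to X\to T$ is
equivariant. Hence $\hat X=(\hat X/T)\times T$.

Choose holomorphic coordinates $(x,y,z)$ at a point of $E$ in which
$E=\{x=y=0\}$, and let $S$ be a small ball in $\{z=0\}$. Then $S$ is a
slice for $T$, and so is a chart of $M$. Its complex orientation
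agrees with the orientation of $M$ exactly when $E$ is positive. The
preimage $\hat S$ of $S$ is the blow-up of $S$ at the origin. Each
orbit in the exceptional divisor maps diffeomorphically onto $E$, and
thus meets $\hat S=\{z=0\}$ once, transversally. So $\hat S$ is a
slice as well, and $\hat X/T$ is obtained from $M$ by replacing $S$
with $\hat S$. This is the stated connected sum.

Let $v_1,v_2$ be the holomorphic vector fields generating the action.
Along $E$ we have $v_2=\tau v_1$ for a nonreal constant $\tau$. The
lift of $v_2-\tau v_1$ is tangent to the fibers $\BP^1$ of the
exceptional divisor, and therefore has a zero there. Being
$T$-invariant, it vanishes along the orbit of this zero. This orbit is
thus a complex curve. It maps holomorphically and equivariantly onto
$E$, and so has the same sign.
\end{proof}

\subsection*{Simply connected four-manifolds}
\begin{dsc}
We now need enough simply connected genus one fibrations. The ones
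below go back to Matsumoto (see \cite{matsumoto1} and
\cite[Section 8.4]{gs}). We describe them in a way which makes their
spin structures visible.
\end{dsc}

\begin{dfn}[Adding pairs of critical points]\label{Dpairs}
Let $h:Y\to\Sigma$ be an oriented circle bundle over an oriented
surface, let $U\subset Y$ be a small ball, and let $k\ge1$. Choose
$2k$ interior points of $U$ on distinct fibers of $h$. Over their
complement in $Y$ take a principal circle bundle which is trivialized
outside $U$, and whose Euler number on small spheres is $+1$ around
$k$ of the points and $-1$ around the others.

Near each of the points choose coordinates $\BC\times\BR$ on $Y$ in
which $h$ is the projection to $\BC$. There our bundle is isomorphic
to
\[
 \BC^2\sm\{0\}\to(\BC\times\BR)\sm\{0\},\qquad
 (x,y)\mapsto\bigl(xy,\pm(|x|^2-|y|^2)\bigr),
\]
where the circle acts with weights $(1,-1)$, and the sign is
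determined by the Euler number. Adding the $2k$ origins gives a
four-manifold $Y\langle k\rangle$, which agrees with $Y\times S^1$
away from $U$.

The composition $Y\langle k\rangle\to Y\to\Sigma$ is a genus one
fibration, equal to $xy$ near each origin, and the circle orbits are
its vanishing cycles. The two signs give opposite orientations, so
there are $k$ positive and $k$ negative critical points.
\end{dfn}

\begin{prp}\label{Pmodels}
Let $n\ge0$ be even and let $k\ge0$, with $(n,k)\ne(0,0)$. There is a
closed simply connected spin four-manifold $M_{n,k}$ with a genus one
fibration over $S^2$ which has $12n+k$ positive and $k$ negative
critical points. It has $\chi=12n+2k$ and $\sigma=-8n$.
\end{prp}
\begin{proof}
We make two observations about Definition \ref{Dpairs}. First, if $Y'$
is $U$, or is $Y$ with $Y$ simply connected, then the part of
$Y\langle k\rangle$ over $Y'$ is simply connected. Indeed, its
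fundamental group is generated by a circle orbit, and an orbit can be
contracted to one of the origins. Second, choose a connection which is
trivial outside $U$. Then the horizontal lift of a framing of $Y$,
together with the generator of the circle action, frames
$Y\langle k\rangle$ off the origins. This gives a spin structure,
which extends over these finitely many points, and away from $U$ it is
given by the product framing of $Y\times S^1$.

For $n=0$ we can thus take $M_{0,k}=S^3\langle k\rangle$, with $h$ the
Hopf fibration.

For $n>0$ let $M_{n,0}$ be the elliptic surface $E(n)$ with $12n$
nodal fibers. It is simply connected, its monodromy group is
$SL_2(\BZ)$, and it is spin because $n$ is even \cite{gs}. The spin
structure induced on a regular fiber is invariant under the monodromy,
so it is the one given by a translation invariant framing of the
torus. On a fibered neighborhood $(D^2\times S^1)\times S^1$ of this
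fiber, the spin structure is therefore given by the product framing.

For $k\ge1$ we replace this neighborhood by
$(D^2\times S^1)\langle k\rangle$, and call the result $M_{n,k}$. By
the second observation it is spin. It is the union, along
$S^2\times S^1$, of the part over $U$ and of the complement of a
tubular neighborhood of a circle in $E(n)$. Both pieces are simply
connected, and hence so is $M_{n,k}$. The values of $\chi$ and
$\sigma$ follow from \ref{Ffib}(\ref{Isign}).
\end{proof}

\begin{thm}\label{Tmain}
Let $M$ be a closed simply connected smooth four-manifold. Assume that
$M$ is not spin, or that $2\chi(M)\ge3|\sigma(M)|$. Then the smooth
manifold $M\times T^2$ admits a complex structure.
\end{thm}
\begin{proof}
We first find a closed simply connected $M'$, with the same
intersection form as $M$, such that $M'\times T$ has an invariant
complex structure.

Suppose that $M$ is not spin, so that its form is odd. The form is
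then $a\langle1\rangle\oplus b\langle-1\rangle$ for some $a,b\ge0$.
This follows from the classification of unimodular forms if it is
indefinite, and from Donaldson's diagonalization theorem
\cite{donaldson} if it is definite. The manifold $M_{0,1}$ has
$b_2=0$, and by Theorem \ref{Tfib} its product with $T$ has an
invariant complex structure with elliptic orbits of both signs.
Applying Lemma \ref{Lblow} to a negative orbit $a$ times and to a
positive orbit $b$ times, we see that we can take
\[
 M'=M_{0,1}\#\,a\,\CP^2\,\#\,b\,\ol{\CP}{}^2 .
\]
(In this case one could also start from the threefold of \cite{gty1},
with the torus action found in \cite{gty2}.)

Suppose that $M$ is spin, and orient it so that $\sigma(M)\le0$. By
Rokhlin's theorem $\sigma(M)=-8n$ with $n$ even. Since
$\chi\equiv\sigma\pmod2$, the inequality says that $\chi(M)=12n+2k$
with $k\ge0$. We have $(n,k)\ne(0,0)$ because $\chi(M)\ge2$. Take
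$M'=M_{n,k}$, to which Theorem \ref{Tfib} applies. The forms of $M$
and $M'$ are both even, of rank $12n+2k-2$ and signature $-8n$. They
are zero if $(n,k)=(0,1)$ and indefinite otherwise, so they are
isomorphic.

By Wall's theorem \cite{wall}, closed simply connected smooth
four-manifolds with isomorphic intersection forms are smoothly
$h$-cobordant. The product with $T$ of an $h$-cobordism between $M$
and $M'$ is an $h$-cobordism of dimension seven, with fundamental
group $\BZ^2$. The Whitehead group of a free abelian group vanishes,
so by the $s$-cobordism theorem $M\times T$ is diffeomorphic to
$M'\times T$.
\end{proof}

\begin{cor}
Let $M$ be a closed simply connected smooth four-manifold. If
$b_2(M)\le41$, or if $M$ admits an Einstein metric, then $M\times T^2$
admits a complex structure.
\end{cor}
\begin{proof}
Einstein four-manifolds satisfy $2\chi\ge3|\sigma|$ by \cite{hitchin}.
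For the other assertion we may assume that $M$ is spin and
$\sigma\ne0$. Then $b_2\ge\frac54|\sigma|+2$ by Furuta's theorem
\cite{furuta}. So $b_2\le41$ forces $|\sigma|=16$ and $b_2\ge22$,
which gives $2\chi\ge48=3|\sigma|$.
\end{proof}

\begin{rmr}
By \ref{Ffib}(\ref{Isign}) every genus one fibration over $S^2$
satisfies $2\chi\ge3|\sigma|$, and the four-manifolds produced by
Lemma \ref{Lblow} are never spin. Thus Theorem \ref{Tmain} contains
all the simply connected cases which these two constructions can
reach. We do not know whether $(K3\#K3)\times T^2$ is complex, or
whether the Hitchin--Thorpe inequality is necessary for an invariant
complex structure on $M\times T$ when $M$ is simply connected and
spin.
\end{rmr}

\begin{exm}
We finish by showing that for $M$ as in Theorem \ref{Tmain}, and for
all $p,r\ge0$, the product $M\times S^{2p+1}\times S^{2r+1}$ admits a
complex structure. We use the associated bundle construction by which
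Gao, Tang and Yan \cite{gty2} proved this for $M=S^4$.

Let $X=M'\times T$ be the threefold from the proof of Theorem
\ref{Tmain}. Since $X$ is compact, the action of $T$ extends to a
holomorphic action of $(\BC^*)^2$. The quotient
\[
 \bigl((\BC^{p+1}\sm\{0\})\times(\BC^{r+1}\sm\{0\})\times X\bigr)
 \big/(\BC^*)^2
\]
is a holomorphic fiber bundle over $\BP^p\times\BP^r$ with fiber $X$.
As a smooth manifold it is
\[
 (S^{2p+1}\times S^{2r+1}\times M'\times T)/T
 \cong S^{2p+1}\times S^{2r+1}\times M'.
\]
The fundamental group is free abelian, so the $s$-cobordism theorem
again allows us to replace $M'$ by $M$.
\end{exm}

\end{document}
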